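\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,url}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Problem}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Rd}{{\R^d}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Optimal transport and tight frames]{Sums of Laplace eigenvalues --- optimal transport and tight frames on arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Among all bounded open sets in $\Rd$, the ball maximizes the sum of the first $n$ Dirichlet eigenvalues divided by the first eigenvalue, up to a factor $1+O(d^{-2/3})$ that is uniform in $n$. The same holds for every ratio $\lambda_k/\lambda_1$. This determines the largest possible value of that ratio as $d\to\infty$, however $k$ depends on $d$.

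Both results come from an explicit inequality, valid in every dimension and for Schr\"odinger operators, that bounds sums of eigenvalue gaps by sums of eigenvalues of the sphere. Its first case is the Payne--P\'olya--Weinberger inequality.

The proof transports the ground state density to a Gaussian and pulls back spherical harmonics, whose gradients form tight frames.
\end{abstract}

\maketitle

\section{\bf Introduction}

How large can the Dirichlet eigenvalues $\lambda_1\le\lambda_2\le\cdots$ of a domain in $\Rd$ be, once the first one is known? This paper answers the question to leading order in high dimensions, for all eigenvalues at once. We prove that every bounded open set $\Omega\subset\Rd$ satisfies
\begin{equation}\label{introeq}
\left.\frac{\lambda_1+\cdots+\lambda_n}{\lambda_1}\right|_\Omega
\le \big(1+Cd^{-2/3}\big)
\left.\frac{\lambda_1+\cdots+\lambda_n}{\lambda_1}\right|_{\text{ball}}
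\qquad\text{for all } n\ge1,
\end{equation}
where $C$ is an absolute constant. The same estimate holds for each ratio $\lambda_k/\lambda_1$.

The starting point is the work of Laugesen and Siudeja \cite{LS11}. They bounded eigenvalue sums of arbitrary length on linear images of symmetric domains, by transplanting eigenfunctions and averaging over rotations with a tight frame identity. They asked for an extension to general convex domains. Their later paper \cite{LS14} treats starlike domains by volume preserving maps, with a factor that in higher dimensions depends on the choice of a homeomorphism of the sphere. Inequality \eqref{introeq} needs no hypothesis on the shape. It also turns any upper bound on $\lambda_1$ into a bound on all the sums, at a cost that vanishes in high dimensions.

Behind \eqref{introeq} lies an explicit inequality. If $0=\sigma_1<\sigma_2\le\cdots$ are the eigenvalues of the unit sphere $S^{d-1}$, then
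\begin{equation}\label{introsphere}
\sum_{j=1}^n(\lambda_j-\lambda_1)\le\frac{4\lambda_1}{d(d-1)}\sum_{j=1}^n\sigma_j
\qquad\text{for all } n\ge1 \text{ and } d\ge2 .
\end{equation}
The case $n=d+1$ is the classical inequality $\lambda_2+\cdots+\lambda_{d+1}\le(d+4)\lambda_1$, due to Payne, P\'olya and Weinberger \cite{PPW} in the plane and to Ashbaugh and Benguria \cite{AB93} in general. Each further eigenspace of the sphere gives a new inequality of the same kind.

\smallskip
The ball was known to be extremal at the two ends of the spectrum. It maximizes $\lambda_2/\lambda_1$ by the theorem of Ashbaugh and Benguria \cite{AB92}. For a fixed domain, Weyl's law and the Faber--Krahn inequality give the comparison with the ball in the limit $k\to\infty$. Recent work on sharp constants for the first $d+1$ eigenvalues includes \cite{LTZ,PPWsum}.

For general $k$, the bounds of Cheng and Yang \cite{CY}, Hermi \cite{He}, and Harrell and Hermi \cite{HH} have leading term $C_d\,k^{2/d}$ with $C_d\to1$ as $d\to\infty$. See also \cite{HS}, the survey \cite{As}, and \cite{Fu} for convex domains. These bounds are not asymptotically sharp. At $k=4^d$, for instance, they give nothing better than $\lambda_k/\lambda_1\le16+o(1)$, while we show that the best constant tends to $9$.

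Our trial functions are multiples of the ground state, as in \cite{PPW}, and as in the work of Laptev \cite{La} and Hermi \cite{He}, where the multipliers are plane waves. Ours are spherical harmonics composed with the optimal transport map from the ground state density to the Gaussian. E.~Milman \cite{Mi} has compared spectra through transport maps that are Lipschitz. No Lipschitz bound is available here. The point is that a tight frame identity makes it unnecessary: the energy of a whole eigenspace involves only the mean square of the derivative of the map. Kolesnikov \cite{Ko} proved that this mean square is at most the Fisher information, which in our case is $4\lambda_1$.

We do not remove the factor $1+Cd^{-2/3}$ from \eqref{introeq}, and we do not address the Neumann conjecture of \cite{LS11}. For Schr\"odinger operators, which our theorems also cover, the error $d^{-2/3}$ has the best possible order.

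\section{\bf Assumptions and notation}

Throughout, $d\ge2$. The letter $C$ denotes absolute constants, whose values may change from line to line.

\subsection*{Eigenvalues}
Let $\Omega\subset\Rd$ be a nonempty bounded open set and $V$ a bounded real function on it. Write $\lambda_1\le\lambda_2\le\cdots$ for the eigenvalues of $-\Delta+V$ with Dirichlet boundary conditions. Fix a real eigenfunction $u\in H^1_0(\Omega)$ for $\lambda_1$ with $\int u^2\,dx=1$, extended by zero to $\Rd$. It is bounded, and its kinetic energy is
\[
E=\int_\Omega|\nabla u|^2\,dx .
\]
Thus $E=\lambda_1$ when $V=0$. The Dirichlet eigenvalues of the Laplacian on the unit ball are denoted by $\beta_1<\beta_2\le\cdots$.

\subsection*{Comparison spectra}
The sphere $S^{d-1}$ has eigenvalues $\Lambda_l=l(l+d-2)$, $l\ge0$. Their multiplicities are denoted by $h_l$. Put
\[
P_L=\binom{L+d}{d},\qquad P_{-1}=0,\qquad H_L=h_0+\cdots+h_L .
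\]
Here $P_L$ is the dimension of the space of polynomials of degree at most $L$. Decomposing polynomials into spherical harmonics gives, for $L\ge1$,
\begin{equation}\label{dims}
P_L=\sum_{l+2m\le L}h_l,\qquad
H_L=P_L-P_{L-2}=\frac{(2L+d-1)\,(L+d-2)!}{(d-1)!\,L!},
\end{equation}
where $l,m\ge0$ in the sum. The \emph{level} $L(k)$ of an index $k\ge1$ is the least $L\ge0$ with $P_L\ge k$.

The spectrum of the sphere grows too fast to capture Weyl's law in $d$ dimensions, so we enlarge it. For $l\ge1$ and $m\in\Z$ define
\[
\omega_{l,m}=\max\Big\{\Lambda_l,\ (d-1)\big(1+4\pi(d+2)m^2\big)\Big\}.
\]
Let $0=\omega_1<\omega_2\le\cdots$ consist of a single $0$ together with all the numbers $\omega_{l,m}$, each repeated $h_l$ times. Since $\omega_{l,0}=\Lambda_l$, we have $\omega_j\le\sigma_j$ for every $j$.

\subsection*{Tight frames}
Vectors $z_1,\dots,z_N$ in a euclidean space form a \emph{tight frame} if $\sum_a(z_a\cdot w)^2$ is a constant multiple of $|w|^2$. They are not required to have equal length. The Hilbert--Schmidt norm of a matrix $M$ is $\|M\|_{HS}$.

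\subsection*{Optimal transport}
Let $\gamma$ be the standard Gaussian probability measure on $\Rd$. A map $T$ \emph{transports} a probability density $\varrho$ to $\gamma$ if
\[
\int f(T(x))\,\varrho(x)\,dx=\int f\,d\gamma\qquad\text{for all } f\in L^1(\gamma).
\]
We need the following case of \cite[Theorem 3.1]{Ko}.

\begin{theorem}[Kolesnikov]\label{kolesnikov}
Let $\varrho$ be a probability density on $\Rd$ that is locally bounded above and locally bounded away from zero. Suppose it has finite second moment and $\sqrt\varrho\in H^1(\Rd)$. Then the gradient of a convex function that transports $\varrho$ to $\gamma$ (the Brenier map $T$) belongs to $H^1_{loc}$, and
\[
\int\|DT\|_{HS}^2\,\varrho\,dx\le4\int|\nabla\sqrt\varrho|^2\,dx .
\]
\end{theorem}

Because $\varrho$ is positive everywhere, the convex function is finite on all of $\Rd$. Hence $T$ is locally bounded.

\section{\bf Upper bounds on eigenvalue sums}

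\subsection*{A universal inequality}
The first theorem contains \eqref{introsphere}.

\begin{theorem}\label{universal}
For every $n\ge1$,
\[
\sum_{j=1}^n(\lambda_j-\lambda_1)\le\frac{4E}{d(d-1)}\sum_{j=1}^n\omega_j\le\frac{4E}{d(d-1)}\sum_{j=1}^n\sigma_j .
\]
\end{theorem}

The right side has a closed form when $n$ completes an eigenspace of the sphere.

\begin{corollary}[Higher Payne--P\'olya--Weinberger inequalities]\label{shells}
Let $V=0$, $L\ge1$ and $n=H_L$. Then
\[
\frac{\lambda_1+\cdots+\lambda_n}{n}\le\left(1+\frac{4L(L+d-1)}{d(d+1)}\right)\lambda_1 .
\]
\end{corollary}

For $L=1$ this is the inequality of \cite{PPW,AB93}. For $L=2$ it says that the mean of the first $d(d+3)/2$ eigenvalues is at most $(1+8/d)\lambda_1$.

\subsection*{The ball as asymptotic maximizer}
Let $M_d(k)$ be the supremum of $\lambda_k/\lambda_1$ over all bounded open sets in $\Rd$, with $V=0$.

\begin{theorem}\label{ball}
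There is an absolute constant $C$ such that the following hold for all $d\ge2$.

\textup{(i)} For all $\Omega$, all $V$ and all $n\ge1$,
\[
\frac1E\sum_{j=1}^n(\lambda_j-\lambda_1)\le\big(1+Cd^{-2/3}\big)\,\frac1{\beta_1}\sum_{j=1}^n(\beta_j-\beta_1).
\]

\textup{(ii)} For all $k\ge1$,
\[
\frac{\beta_k}{\beta_1}\le M_d(k)\le\big(1+Cd^{-2/3}\big)\frac{\beta_k}{\beta_1}
\qquad\text{and}\qquad
\left|\frac{M_d(k)}{\big(1+2L(k)/d\big)^2}-1\right|\le Cd^{-2/3}.
\]
\end{theorem}

Taking $V=0$ in (i) and adding $n$ to both sides gives \eqref{introeq}. Part (i) is stronger than \eqref{introeq} for low eigenvalues, since its error is relative to the gaps.

Define $g(x)=(1+x)\log(1+x)-x\log x$. This function increases continuously from $g(0)=0$ to $\infty$.

\begin{corollary}[The limiting profile]\label{profile}
Let $x\ge0$. If $d\to\infty$ and $d^{-1}\log k\to g(x)$, then $M_d(k)\to(1+2x)^2$.
\end{corollary}

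In this regime the earlier bounds $C_d\,k^{2/d}$ tend to $e^{2g(x)}$. The ratio of the true value to that one tends to $4/e^2$ as $x\to\infty$. For small $x$, the excess over $1$ falls from about $2x\log(1/x)$ to about $4x$. The example in the introduction is $x=1$.

\subsection*{Convex domains}
For a bounded convex domain containing the origin, with outer normal $\mathbf n$, put
\[
G(\Omega)=\frac1{d\,|\Omega|}\int_{\partial\Omega}\frac{dS}{x\cdot\mathbf n}.
\]
This is a second moment of the polar dual. Indeed, the point $\mathbf n/(x\cdot\mathbf n)$ lies on the boundary of the polar dual, and $G$ is the mean of its squared length for the probability measure $(x\cdot\mathbf n)\,dS/(d\,|\Omega|)$.

\begin{corollary}\label{convex}
If $\Omega$ is a bounded convex domain containing the origin and $V=0$, then for all $n\ge1$,
\[
\lambda_1+\cdots+\lambda_n\le\big(1+Cd^{-2/3}\big)\,G(\Omega)\,(\beta_1+\cdots+\beta_n).
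\]
\end{corollary}

If $\Omega$ is the image of the unit ball under a matrix $A$, then $G(\Omega)=\|A^{-1}\|_{HS}^2/d$. So the corollary extends the Dirichlet bound of Laugesen and Siudeja for ellipsoids \cite[Theorem 3.1]{LS11} to all convex domains, up to the stated factor.

\subsection*{Understanding the error factor}
The factor in Theorem \ref{ball} reflects the difference between a hard wall and a Gaussian tail. With $\nu=d/2-1$, the first positive zero of the Bessel function $J_\nu$ has the expansion \cite[\S10.21(vii)]{NIST}
\begin{equation}\label{airy}
j_{\nu,1}=\nu+a\,\nu^{1/3}+b\,\nu^{-1/3}+O(\nu^{-1}),\qquad a=1.8557\ldots,
\end{equation}
for a constant $b$. Our proof sees only the leading term.

\subsubsection*{Example: The harmonic oscillator}
Let $V=|x|^2$ on a ball about the origin whose radius tends to infinity. Then $E\to d/2$, and $\lambda_j-\lambda_1\to2$ for $2\le j\le d+1$. Thus Theorem \ref{universal} becomes an equality in the limit when $n=d+1$, and the left side of Theorem \ref{ball}(i) tends to $4$. For the ball, \eqref{airy} gives
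\[
\frac1{\beta_1}\sum_{j=1}^{d+1}(\beta_j-\beta_1)=d\left(\frac{j_{\nu+1,1}^2}{j_{\nu,1}^2}-1\right)
=4\left(1-\frac{2a}{3}\,\nu^{-2/3}+O(\nu^{-1})\right).
\]
Therefore $Cd^{-2/3}$ cannot be replaced by $o(d^{-2/3})$ in Theorem \ref{ball}(i).

\section{\bf Open problem --- exact maximality}

The example uses a potential, so it leaves room for an exact result when $V=0$.

\begin{problem}
Does the ball maximize $(\lambda_1+\cdots+\lambda_n)/\lambda_1$ among bounded open sets in $\Rd$, for every $n$ and $d$?
\end{problem}

The case $n=2$ is the theorem of \cite{AB92}. The case $n=d+1$ is the sum conjecture of Payne, P\'olya and Weinberger, for which see \cite{PPWsum}. Letting $n\to\infty$ would recover the Faber--Krahn inequality.

Our method does not apply to Neumann or Robin conditions. In those cases the ground state, extended by zero, does not belong to $H^1(\Rd)$.

\section{\bf Proofs}

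On complex valued functions $v\in H^1_0(\Omega)$ consider the nonnegative form
\[
Q[v]=\int_\Omega\big(|\nabla v|^2+(V-\lambda_1)|v|^2\big)\,dx .
\]
We use the \textbf{Rayleigh--Poincar\'e principle} as follows. If the Gram matrix $\Gamma$ of $v_1,\dots,v_n$ in $L^2(\Omega)$ satisfies $\Gamma\ge c\,\mathrm{Id}$ with $c>0$, then
\begin{equation}\label{RP}
\sum_{j=1}^n(\lambda_j-\lambda_1)\le\frac1c\sum_{j=1}^nQ[v_j].
\end{equation}
Indeed, let $A\ge0$ be the matrix of $Q$ on these functions. After orthonormalization, the usual principle bounds the left side by $\tr(\Gamma^{-1}A)\le c^{-1}\tr A$.

If $\phi\in H^1(\Omega)$ is bounded, then $u\phi$ and $u|\phi|^2$ belong to $H^1_0(\Omega)$, and
\[
|\nabla(u\phi)|^2=u^2|\nabla\phi|^2+\nabla u\cdot\nabla\big(u|\phi|^2\big).
\]
Testing the equation for $u$ against $u|\phi|^2$ yields the ground state identity
\begin{equation}\label{groundstate}
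Q[u\phi]=\int_\Omega|\nabla\phi|^2u^2\,dx .
\end{equation}

\subsection*{Tight frame identities}
Let $Y_{l,1},\dots,Y_{l,h_l}$ be a real orthonormal basis of the spherical harmonics of degree $l$, with respect to the uniform probability measure on $S^{d-1}$. The next lemma is classical. It says in particular that their gradients form a tight frame in each tangent space.

\begin{lemma}\label{frame}
At every $\theta\in S^{d-1}$, and for every real tangent vector $w$ at $\theta$,
\[
\sum_aY_{l,a}^2=h_l,\qquad
\sum_aY_{l,a}\nabla Y_{l,a}=0,\qquad
\sum_a(\nabla Y_{l,a}\cdot w)^2=\frac{h_l\Lambda_l}{d-1}\,|w|^2 .
\]
\end{lemma}

\begin{proof}
The sums do not depend on the choice of orthonormal basis, so they are invariant under the orthogonal group. Hence $\sum_aY_{l,a}^2$ and $\sum_a|\nabla Y_{l,a}|^2$ are constant. Integration shows that they equal $h_l$ and $h_l\Lambda_l$. Differentiating the first gives the second identity.

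The third sum is a quadratic form in $w$ that is invariant under the stabilizer of $\theta$, which is the full orthogonal group of the tangent space. So it is a multiple of $|w|^2$, and its trace $h_l\Lambda_l$ determines the multiple.
\end{proof}

Write $y=r\theta$ in polar coordinates. Let $F$ be the distribution function of $r$ under the probability measure $d^{-1}|y|^2\,d\gamma$, so that
\[
F'(r)=\frac{r^{d+1}e^{-r^2/2}}{2^{d/2}\,\Gamma(d/2+1)} .
\]
For $l\ge1$, $m\in\Z$ and $1\le a\le h_l$, define
\[
f_{l,m,a}(y)=\frac r{\sqrt d}\,e^{2\pi imF(r)}\,Y_{l,a}(\theta).
\]
The factor $r$ keeps the gradient bounded at the origin. The exponential supplies radial modes without changing the modulus.

\begin{lemma}\label{model}
The functions $f_{l,m,a}$ and the constant $1$ are orthonormal in $L^2(\gamma)$. For all $y\ne0$ and $w\in\Rd$,
\begin{equation}\label{pointwise}
\sum_{a=1}^{h_l}\big|\nabla f_{l,m,a}(y)\cdot w\big|^2\le\frac{h_l\,\omega_{l,m}}{d(d-1)}\,|w|^2 .
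\end{equation}
\end{lemma}

\begin{proof}
The angular factors are orthonormal and have mean zero. The radial inner products are $\int_0^\infty e^{2\pi i(m-m')F}F'\,dr=\delta_{mm'}$. This proves orthonormality.

Put $p=d/2+1$ and $t=r^2/2$. Then $rF'(r)=2t^pe^{-t}/\Gamma(p)$, which is largest at $t=p$. Stirling's inequality $\Gamma(p)\ge\sqrt{2\pi}\,p^{p-1/2}e^{-p}$ gives $(rF')^2\le(d+2)/\pi$.

Split $w=w_r\theta+w_\tau$ with $w_\tau\perp\theta$. Then
\[
\nabla f_{l,m,a}\cdot w=\frac{e^{2\pi imF}}{\sqrt d}\Big[(1+2\pi im\,rF')\,Y_{l,a}\,w_r+\nabla Y_{l,a}\cdot w_\tau\Big].
\]
Take the squared modulus and sum over $a$. By Lemma \ref{frame} the cross terms cancel, leaving
\[
\frac{h_l}{d}\left[\big(1+4\pi^2m^2(rF')^2\big)w_r^2+\frac{\Lambda_l}{d-1}\,|w_\tau|^2\right].
\]
Both coefficients in the bracket are at most $\omega_{l,m}/(d-1)$.
\end{proof}

\subsection*{Proof of Theorem \ref{universal}}
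We first make the ground state density positive everywhere. Let $\varphi$ be the density of $\gamma$, and for $0<\e<1$ put
\[
\varrho=(1-\e)u^2+\e\varphi .
\]
By the Cauchy--Schwarz inequality, $|\nabla\sqrt\varrho|^2\le(1-\e)|\nabla u|^2+\e|\nabla\sqrt\varphi|^2$. Also $4\int|\nabla\sqrt\varphi|^2dx=d$. So Theorem \ref{kolesnikov} provides a map $T$, transporting $\varrho$ to $\gamma$, which is bounded and of class $H^1$ on $\Omega$. Since $(1-\e)u^2\le\varrho$, it satisfies
\begin{equation}\label{energy}
\int_\Omega\|DT\|_{HS}^2\,u^2\,dx\le4E+\frac{\e d}{1-\e}=:4E_\e .
\end{equation}

Define trial functions $v_{l,m,a}=u\,(f_{l,m,a}\circ T)$. Each $f=f_{l,m,a}$ is Lipschitz, vanishes at the origin and is smooth elsewhere. Moreover $T\ne0$ almost everywhere, because $\gamma$ has no atom. Cutting $f$ off near the origin and passing to the limit, we see that $f\circ T$ is a bounded function in $H^1(\Omega)$, with
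\[
\partial_i(f\circ T)=\nabla f(T)\cdot\partial_iT\qquad\text{almost everywhere.}
\]
Apply \eqref{pointwise} with $y=T(x)$ and $w=\partial_iT(x)$, and sum over $i$. Together with \eqref{groundstate} and \eqref{energy}, this gives
\begin{equation}\label{block}
\frac1{h_l}\sum_{a=1}^{h_l}Q[v_{l,m,a}]\le\frac{4E_\e}{d(d-1)}\,\omega_{l,m}.
\end{equation}

Arrange the pairs $(l,m)$ in order of increasing $\omega_{l,m}$. The list $\omega_1,\dots,\omega_n$ consists of $0$, some complete blocks of $h_l$ equal numbers, and possibly $q$ numbers from one further block. As trial functions take $u$, for which $Q[u]=0$, all the functions of the complete blocks, and the $q$ functions of least energy in the last block. The mean energy of these $q$ functions is at most the mean over their block. Thus we have $n$ functions $v_1,\dots,v_n$ with
\[
\sum_{j=1}^nQ[v_j]\le\frac{4E_\e}{d(d-1)}\sum_{j=1}^n\omega_j .
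\]

It remains to check that they are nearly orthonormal. Let $f$ and $\tilde f$ be any two functions from the blocks involved, or the constant $1$. This is a finite family that does not depend on $\e$. By the transport property,
\[
(1-\e)\int f(T)\,\overline{\tilde f(T)}\,u^2\,dx=\int f\,\overline{\tilde f}\,d\gamma-\e\int f(T)\,\overline{\tilde f(T)}\,\varphi\,dx .
\]
Since $\e\varphi\le\varrho$, the Cauchy--Schwarz inequality bounds the last term in modulus by
\[
\e^{1/2}\left(\int|f(T)\tilde f(T)|^2\varrho\,dx\right)^{1/2}=\e^{1/2}\,\|f\tilde f\|_{L^2(\gamma)} .
\]
By Lemma \ref{model}, the Gram matrix of $v_1,\dots,v_n$ therefore tends to the identity as $\e\to0$. Now \eqref{RP} gives the first inequality of the theorem. The second follows from $\omega_j\le\sigma_j$. \qed

\subsection*{Proof of Corollary \ref{shells}}
The formula for $H_L$ in \eqref{dims} gives
\[
h_L\Lambda_L=\frac{(2L+d-2)\,(L+d-2)!}{(d-2)!\,(L-1)!},\qquad L\ge1 .
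\]
Using
\[
(2L+d-1)(L+d-1)-(2L+d-3)(L-1)=(d+1)(2L+d-2),
\]
we obtain
\[
H_L\,L(L+d-1)-H_{L-1}\,(L-1)(L+d-2)=\frac{d+1}{d-1}\,h_L\Lambda_L .
\]
Summing over the degrees shows that $\sigma_1+\cdots+\sigma_n=\frac{d-1}{d+1}\,n\,L(L+d-1)$ when $n=H_L$. Substitute this into Theorem \ref{universal}. \qed

\subsection*{Comparison of the spectra}
To prove Theorem \ref{ball} we compare both the spectrum of the ball and the sequence $\omega_j$ with the sequence $\Lambda_{L(j)}$.

\begin{lemma}\label{ballgaps}
For every $k\ge1$ we have $\beta_k-\beta_1\ge\Lambda_{L(k)}$. Moreover,
\[
\beta_1\le\big(1+Cd^{-2/3}\big)\frac{(d-1)^2}4 .
\]
\end{lemma}

\begin{proof}
The eigenvalues of the ball are $j_{\nu+l,m+1}^2$ for $l,m\ge0$, with multiplicity $h_l$. Here $j_{\alpha,s}$ is the $s$th positive zero of $J_\alpha$. In particular $\beta_1=j_{\nu,1}^2$, so the second assertion follows from \eqref{airy}.

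At a positive zero $x$ of $J_\alpha$, the recurrence relations give $J_{\alpha+2}(x)=-2(\alpha+1)J_\alpha'(x)/x$. These values alternate in sign, and hence $j_{\alpha+2,s}<j_{\alpha,s+1}$. Iterating, $j_{\nu+l,m+1}\ge j_{\nu+l+2m,1}$.

The radial operator in degree $L$ exceeds the one in degree $0$ by the potential $\Lambda_L/r^2$, which is at least $\Lambda_L$ on the unit ball. So $j_{\nu+L,1}^2\ge\beta_1+\Lambda_L$, and therefore
\[
j_{\nu+l,m+1}^2\ge\beta_1+\Lambda_{l+2m}.
\]
By \eqref{dims}, at most $P_{L-1}$ eigenvalues of the ball are less than $\beta_1+\Lambda_L$. Since $k>P_{L(k)-1}$, the first assertion follows.
\end{proof}

For $L\ge1$, let $N(L)$ be the number of indices $j$ with $\omega_j\le\Lambda_L$. We will use the elementary relations
\begin{equation}\label{ratios}
\frac{P_{L-1}}{P_L}=\frac L{L+d},\qquad
\frac{P_{L-2}}{P_L}\le\Big(\frac L{L+d}\Big)^2,\qquad
\frac{P_{L+s}}{P_L}\ge\Big(1+\frac s{L+d}\Big)^d .
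\end{equation}

\begin{lemma}\label{count}
For $L\ge1$ we have $N(L)\ge H_L$ and $N(L)\ge P_L/9$. If $R\ge1$ and the integer $s$ satisfies $s\ge(L+d)\big((9R)^{1/d}-1\big)$, then $N(L+s)\ge RP_L$.
\end{lemma}

\begin{proof}
We have $\Lambda_L-(d-1)=(L-1)(L+d-1)$. Thus $\omega_{l,m}\le\Lambda_L$ exactly when $l\le L$ and $|m|\le x$, where
\[
x=\sqrt{\frac{(L-1)(L+d-1)}{4\pi(d-1)(d+2)}}\ge\frac{L-1}{4d}.
\]
The last step uses $(d-1)(d+2)\le9d^2/8$. Hence
\[
N(L)=1+\big(2\lfloor x\rfloor+1\big)(H_L-1)\ge H_L .
\]

Put $X=\max\{1,x\}$. Since $2\lfloor x\rfloor+1\ge X$ and $H_L\ge3$, we also have $N(L)\ge\frac23XH_L$. By \eqref{dims} and \eqref{ratios},
\[
H_L\ge P_L-P_{L-1}=\frac d{L+d}\,P_L .
\]
Finally $L+d\le4dx+1+d\le\frac{11}2\,dX$. Combining these estimates gives $N(L)\ge\frac4{33}P_L\ge P_L/9$.

The last assertion follows from this bound at $L+s$ and the third relation in \eqref{ratios}.
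\end{proof}

\begin{lemma}\label{sums}
For every $n\ge1$,
\[
\sum_{j=1}^n\omega_j\le\big(1+Cd^{-2/3}\big)\sum_{j=1}^n\Lambda_{L(j)} .
\]
\end{lemma}

\begin{proof}
Both terms with $j=1$ vanish. We compare the remaining terms one level at a time. Fix $L\ge1$, so that the indices of level $L$ are those with $P_{L-1}<j\le P_L$.

Since $9^{1/d}-1\le8/d$, Lemma \ref{count} applies with $R=1$ and $s=\lceil8(L+d)/d\rceil$. For every index of level $L$ it gives
\begin{equation}\label{termwise}
\omega_j\le\Lambda_{L+s}\le\Big(1+\frac sL\Big)^2\Lambda_L\le\Big(1+\frac9L+\frac8d\Big)^2\Lambda_L .
\end{equation}
If $L\ge d^{2/3}$, this is the required estimate, term by term.

Now let $L<d^{2/3}$. Call an index $j$ of level $L$ \emph{good} if $j\le H_L$, and \emph{bad} otherwise. A good index has $\omega_j\le\Lambda_L$ by Lemma \ref{count}. A bad one has $\omega_j\le196\,\Lambda_L$ by \eqref{termwise}. By \eqref{dims} and \eqref{ratios}, the number of good indices is
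\[
P_L-P_{L-1}-P_{L-2}\ge\frac{P_L}4,
\]
and the number of bad ones is $P_{L-2}\le d^{-2/3}P_L$. The good indices come first. So if the sum contains a bad index of level $L$, then it contains all the good ones, and the bad terms contribute at most $784\,d^{-2/3}$ times the sum of $\Lambda_L$ over the good indices.
\end{proof}

\subsection*{Proof of Theorem \ref{ball}}
(i) By Theorem \ref{universal} and Lemmas \ref{sums} and \ref{ballgaps},
\[
\frac1E\sum_{j=1}^n(\lambda_j-\lambda_1)\le\frac{4\big(1+Cd^{-2/3}\big)}{d(d-1)}\sum_{j=1}^n(\beta_j-\beta_1).
\]
The bound on $\beta_1$ in Lemma \ref{ballgaps} shows that $4/\big(d(d-1)\big)\le(1+Cd^{-2/3})/\beta_1$. This proves (i).

(ii) Let $V=0$. The case $k=1$ is trivial, so suppose $k\ge2$ and put $L=L(k)$. Let $s$ be the least integer allowed by Lemma \ref{count} with $R=d$. Then
\[
s\le C\,\frac{\log d}d\,(L+d)\qquad\text{and}\qquad N(L+s)\ge dP_L\ge dk .
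\]
Apply Theorem \ref{universal} with $n=dk$, keeping only the terms with $j\ge k$ on the left:
\[
(d-1)k\,(\lambda_k-\lambda_1)\le\frac{4\lambda_1}{d(d-1)}\,dk\,\Lambda_{L+s}.
\]
Hence $M_d(k)\le1+4\Lambda_{L+s}/(d-1)^2$. Define
\[
A=1+\frac{4\Lambda_L}{(d-1)^2}=\frac{(2L+d-2)^2+2d-3}{(d-1)^2}.
\]
The second expression shows that $A=(1+2L/d)^2\big(1+O(1/d)\big)$, uniformly in $L$. Since $\Lambda_L\ge L^2$, the first shows that $(L+d)^2\le8(d-1)^2A$. Also
\[
\Lambda_{L+s}-\Lambda_L=s(2L+s+d-2)\le C\,\frac{\log d}d\,(L+d)^2 .
\]
Therefore $M_d(k)\le(1+Cd^{-1}\log d)\,A$. In the other direction, Lemma \ref{ballgaps} gives
\[
M_d(k)\ge\frac{\beta_k}{\beta_1}\ge1+\frac{\Lambda_L}{\beta_1}\ge\frac A{1+Cd^{-2/3}} .
\]
Both statements in (ii) follow from these two bounds. \qed

\subsection*{Proof of Corollary \ref{profile}}
By Stirling's formula, $d^{-1}\log P_L\to g(t)$ whenever $d\to\infty$ and $L/d\to t$. Since $g$ is strictly increasing and $P_{L(k)-1}<k\le P_{L(k)}$, the hypothesis forces $L(k)/d\to x$. Now apply Theorem \ref{ball}(ii). \qed

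\subsection*{Proof of Corollary \ref{convex}}
Freitas and Krej\v{c}i\v{r}\'{\i}k \cite{FK} proved that $\lambda_1\le G(\Omega)\,\beta_1$, extending a planar result of P\'olya and Szeg\H{o}. Substitute this bound into \eqref{introeq}. \qed

\end{document}
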